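\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\usepackage[a4paper, twoside=false, vmargin={2cm,3cm}, includehead]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CH}{{\mathcal H}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Generalized Pythagorean pairs via invariant means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis, Klurman, and Moreira proved that if $a,b,c$ are nonzero integers and $ac$ or $bc$ is a square, then every set of positive multiplicative density contains distinct $x,y$ with $ax^2+by^2=cz^2$ for some positive integer $z$. We give a short proof of this theorem that uses no Gowers norms, no concentration estimates, and no facts about primes or multiplicative functions. It consists of two applications of the Cauchy--Schwarz inequality to affinely invariant means on $\Q$. The main observation is that these means are closed under convolution with respect to the group law of a conic.
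\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Partition regularity results}
Erd\H{o}s and Graham asked whether every finite coloring of $\N$ admits a monochromatic solution of $x^2+y^2=z^2$. Much of the progress on this question, and on its analogue for
\begin{equation}\label{E:abc}
ax^2+by^2=cz^2,
\end{equation}
concerns the variant in which the color of one variable is left free.

\begin{definition}
Equation \eqref{E:abc} is \emph{partition regular with respect to $x,y$} if, however $\N$ is finitely colored, it has a solution $x,y,z\in\N$ in which $x$ and $y$ are different numbers of the same color.
\end{definition}

Frantzikinakis and Host \cite{FH17} established this property when $ac$, $bc$, and $(a+b)c$ are all squares. Frantzikinakis, Klurman, and Moreira removed the third condition in \cite{FKM23}, and then showed that either of the first two is enough.

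\begin{theorem}[{\cite[Theorem~1.2]{FKM24}}]\label{T:Partition}
Let $a,b,c$ be nonzero integers such that $ac$ or $bc$ is a square. Then \eqref{E:abc} is partition regular with respect to $x,y$.
\end{theorem}

The proof in \cite{FKM24} separates multiplicative functions into aperiodic and pretentious ones. For the first class it needs the Gowers uniformity theorem of \cite{FH17} and an orthogonality criterion over quadratic fields due to Sun \cite{Su23}. For the second it develops concentration estimates along binary quadratic forms. Later work on pairs, such as the extension to imaginary quadratic rings in \cite{DFKS26}, the ergodic theorem of Leng \cite{Le26}, and the quantitative bound of Xiao \cite{Xi26}, also combines uniformity with concentration.

Our purpose is to prove Theorem~\ref{T:Partition}, along with its density and parametric forms, without these tools. Beyond basic Hilbert space theory and limits along an ultrafilter, we only use the amenability of abelian groups. The separate results of \cite{FKM24} on the case where $(a+b)c$ is a square, in which regularity is conditional on an Elliott-type conjecture, are not treated here.

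\subsection{Density regularity results}
A sequence $\Phi=(\Phi_K)$ of finite non-empty subsets of $\N$ is a \emph{multiplicative F\o lner sequence} if $|\Phi_K\cap x\Phi_K|/|\Phi_K|\to1$ for each $x\in\N$. For $\Lambda\subset\N$ we put
$$
\bar d_\Phi(\Lambda):=\limsup_{K\to\infty}\frac{|\Lambda\cap\Phi_K|}{|\Phi_K|}.
$$
Such sequences exist, and $\bar d_\Phi$ is subadditive, so it is positive on some class of any finite coloring. Hence the next statement contains Theorem~\ref{T:Partition}.

\begin{theorem}[{\cite[Theorem~1.9]{FKM24}}]\label{T:Density}
Let $a,b,c$ be nonzero integers such that $ac$ or $bc$ is a square. If $\Lambda\subset\N$ has $\bar d_\Phi(\Lambda)>0$ for some multiplicative F\o lner sequence $\Phi$, then \eqref{E:abc} has a solution with $x,y\in\Lambda$ distinct and $z\in\N$.
\end{theorem}

\subsection{Parametric form}
After exchanging $x$ with $y$ and changing the sign of the equation if necessary, we can assume that $a,c>0$ and $ac=e^2$ with $e\in\N$. Then \eqref{E:abc} is solved by
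\begin{equation}\label{E:param}
x=kc\,(am^2-bn^2),\qquad y=2kac\,mn,\qquad z=ke\,(am^2+bn^2).
\end{equation}
This leads to the following statement, which is \cite[Theorem~1.12]{FKM24} with an explicit lower bound in place of positivity.

\begin{theorem}\label{T:Parametric}
Let $\alpha,\gamma\in\N$ and $\beta\in\Z\setminus\{0\}$, and put
$$
P_1(m,n):=\alpha m^2+\beta n^2,\qquad P_2(m,n):=\gamma mn.
$$
Let $\Phi$ be a multiplicative F\o lner sequence, $\Lambda\subset\N$, and $\varepsilon>0$. Then there are $m,n\in\N$, with $m/n$ arbitrarily large, such that $P_1(m,n)>P_2(m,n)>0$ and
$$
\bar d_\Phi\big(P_1(m,n)^{-1}\Lambda\cap P_2(m,n)^{-1}\Lambda\big)>\bar d_\Phi(\Lambda)^2-\varepsilon.
$$
\end{theorem}

To deduce Theorem~\ref{T:Density}, take $(\alpha,\beta,\gamma):=(ac,-bc,2ac)$ and $\varepsilon:=\bar d_\Phi(\Lambda)^2$, and choose $m/n$ so large that $am^2+bn^2>0$. The intersection above is non-empty, and inserting any of its elements $k$ into \eqref{E:param} gives the required solution. So it remains to prove Theorem~\ref{T:Parametric}.

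\subsection{Notation}
We write $\N=\{1,2,\dots\}$, $\Q^\times=\Q\setminus\{0\}$, and $A^{-1}\Lambda=\{k\in\N\colon Ak\in\Lambda\}$.

A \emph{mean} on a set is a positive linear functional $\mu$ on the space of all bounded complex functions on that set, with $\mu(1)=1$. We write $\E_{t\sim\mu}F(t)$ for $\mu(F)$. Positivity implies the Cauchy--Schwarz inequality $|\mu(F)|^2\le\mu(|F|^2)$. An iterated average $\E_{s\sim\mu}\E_{t\sim\nu}$ is a mean on the product set. Fubini's theorem fails for means, and we never change the order of two such averages.

A function $F$ is \emph{null} if $\{t\colon |F(t)|\ge\varepsilon\}$ is finite for every $\varepsilon>0$.

Finally, $(U_q)_{q\in\Q^\times}$ denotes a unitary representation of the multiplicative group $\Q^\times$ on a Hilbert space $\CH$, and $\Pi$ is the orthogonal projection onto the vectors fixed by every $U_q$.

\section{Roadmap to the proof}\label{S:Roadmap}

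The ratio $P_1(m,n)/P_2(m,n)$ depends only on $t=m/n$. We average directly over this rational variable.

\begin{definition}
A mean $\mu$ on $\Q$ is \emph{invariant} if
$$
\E_{t\sim\mu}F(qt+h)=\E_{t\sim\mu}F(t)
$$
for all $q\in\Q^\times$, $h\in\Q$, and bounded $F\colon\Q\to\C$.
\end{definition}

Invariant means exist (Lemma~\ref{L:Existence}). They give mass zero to bounded sets, and in particular to finite sets, because such sets have infinitely many disjoint translates. Hence null functions have average $0$, and we may average bounded functions that are undefined at finitely many points.

From now on we fix $d\in\Q^\times$, which may or may not be a square, and let
$$
r(t):=\frac{t^2-d}{t}.
$$
In Section~\ref{S:Proof} we derive Theorem~\ref{T:Parametric} from the following mean ergodic theorem.

\begin{theorem}\label{T:Ergodic}
There are invariant means $\mu_1,\mu_2,\dots$ such that for every unitary representation $U$ of $\Q^\times$, all $u,v\in\CH$, and all $N\in\N$, we have
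$$
\Big|\frac1N\sum_{j=1}^N\E_{t\sim\mu_j}\langle U_{r(t)}u,v\rangle-\langle\Pi u,v\rangle\Big|\le\frac{\|u\|\,\|v\|}{\sqrt N}.
$$
\end{theorem}

\subsection{Proof plan for Theorem~\ref{T:Ergodic}}
Let $G$ be the group of units of the ring $\Q[X]/(X^2-d)$, taken modulo $\Q^\times$. Every class other than the identity has exactly one representative $t+X$, and the values of $t\in\Q$ that occur are those with $t^2\ne d$. Denoting the identity by $\infty$, we identify
$$
G=\{t\in\Q\colon t^2\neq d\}\cup\{\infty\}.
$$
Since $(s+X)(t+X)=(st+d)+(s+t)X$, the group law is
\begin{equation}\label{E:law}
s\oplus t=\frac{st+d}{s+t}=s+\frac{d-s^2}{s+t}\qquad(s,t\neq\infty,\ s+t\ne0).
\end{equation}
The sets $G$ and $\Q$ differ in at most three points, so invariant means can be regarded as means on $G$. We define their convolution by
$$
(\mu*\nu)(F):=\E_{s\sim\mu}\E_{t\sim\nu}F(s\oplus t).
$$
Although affine maps do not respect the operation $\oplus$, the following holds.

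\begin{proposition}\label{P:Convolution}
If $\mu$ and $\nu$ are invariant means, then so is $\mu*\nu$.
\end{proposition}

The other ingredient is a correlation estimate. It holds for \emph{every} invariant mean, and so it can be applied to convolution powers.

\begin{proposition}\label{P:Correlation}
If $\nu$ is an invariant mean and $u\in\CH$ satisfies $\Pi u=0$, then the function
$$
s\mapsto\E_{t\sim\nu}\langle U_{r(s\oplus t)}u,U_{r(t)}u\rangle,\qquad s\in G,
$$
is null.
\end{proposition}

We prove Proposition~\ref{P:Correlation} in Section~\ref{S:Correlation} and Proposition~\ref{P:Convolution} in Section~\ref{S:Means}.

\begin{proof}[Proof of Theorem~\ref{T:Ergodic} assuming Propositions~\ref{P:Convolution} and \ref{P:Correlation}]
Take any invariant mean $\mu$, and set $\mu_1:=\mu$ and $\mu_{j+1}:=\mu*\mu_j$. These means are invariant by Proposition~\ref{P:Convolution}. Replacing $u$ by $u-\Pi u$, we can assume that $\Pi u=0$.

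Define $\varphi\colon G\to\CH$ by $\varphi(t):=U_{r(t)}u$ for $t\ne0,\infty$, and $\varphi(0)=\varphi(\infty):=0$. On $G^N$ consider the mean and the functions
$$
\mathbf E:=\E_{t_N\sim\mu}\cdots\E_{t_1\sim\mu},\qquad
\varphi_j:=\varphi(t_j\oplus\dots\oplus t_1),\quad j=1,\dots,N.
$$
By the definition of $\mu_j$ we have $\mathbf E\langle\varphi_j,v\rangle=\E_{t\sim\mu_j}\langle U_{r(t)}u,v\rangle$.

Let $i<j$, and write $s=t_j\oplus\dots\oplus t_{i+1}$ and $t=t_i\oplus\dots\oplus t_1$. The variables in $t$ are averaged before those in $s$, so
$$
\mathbf E\langle\varphi_j,\varphi_i\rangle=\E_{s\sim\mu_{j-i}}\E_{t\sim\mu_i}\langle\varphi(s\oplus t),\varphi(t)\rangle.
$$
By Proposition~\ref{P:Correlation} for $\nu=\mu_i$, the inner average is a null function of $s$. Hence the outer average is $0$. Thus $\varphi_1,\dots,\varphi_N$ are orthogonal with respect to $\mathbf E$, and the Cauchy--Schwarz inequality gives
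\[
\Big|\mathbf E\Big\langle\frac1N\sum_{j=1}^N\varphi_j,v\Big\rangle\Big|^2
\le\|v\|^2\;\mathbf E\Big\|\frac1N\sum_{j=1}^N\varphi_j\Big\|^2
\le\frac{\|u\|^2\|v\|^2}{N}.\qedhere
\]
\end{proof}

\begin{remarks}
$\bullet$ Averages over a field that are invariant under both addition and multiplication were used by Bergelson and Moreira \cite{BM17}, in the form of double F\o lner sequences, to find patterns $\{x+y,xy\}$. Here, dilation invariance takes over the role of the multiplicative averaging over the modulus $Q$ in \cite{FKM23,FKM24}.

$\bullet$ The idea of removing a quadratic form by multiplying in the corresponding quadratic ring and applying Cauchy--Schwarz comes from \cite[Theorem~9.7]{FH17}; see also \cite{Su23} and \cite[Section~3]{FKM24}. There it is carried out with prime elements and the Daboussi--K\'atai criterion \cite{Ka86}. The argument above is modeled instead on the van der Corput lemma for idempotent ultrafilters (see \cite{BMc07}).

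$\bullet$ For the Pythagorean forms and a different averaging scheme, a mean ergodic theorem with the same limit is contained in \cite[Theorem~3.1]{Le26}.
\end{remarks}

\section{Vanishing of correlations}\label{S:Correlation}

In this section $\nu$ is a fixed invariant mean and $\E_t$ stands for $\E_{t\sim\nu}$.

\subsection{Two linear factors}
If $g,h\in\Q$ are distinct, the substitution $t\mapsto(g-h)t-h$ turns $(t+g)/(t+h)$ into $(t+1)/t$. Therefore, for all $v,v'\in\CH$,
\begin{equation}\label{E:two}
\E_t\langle U_{t+g}v,U_{t+h}v'\rangle=\E_t\langle U_{(t+1)/t}v,v'\rangle\qquad(g\ne h).
\end{equation}
We will not need the value of the right side, only that it does not depend on $g,h$.

\subsection{Three linear factors}
For $g,h\in\Q^\times$ let $C(g,h)$ be the operator on $\CH$ determined by
$$
\langle C(g,h)u,v\rangle=\E_t\big\langle U_{\frac{t}{(t+g)(t+h)}}u,v\big\rangle,\qquad u,v\in\CH.
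$$
It has norm at most $1$ and commutes with every $U_q$. Moreover,
\begin{equation}\label{E:sym}
C(g,h)=C(h,g),\qquad C(qg,qh)=U_q^{-1}C(g,h)\quad(q\in\Q^\times),
\end{equation}
where the second identity comes from the substitution $t\mapsto qt$. We first show that dilating only one of the two arguments has almost no effect.

\begin{lemma}\label{L:Dilate}
For every $w\in\CH$ and $q\in\Q^\times$, the function
$$
D(h):=\|C(1,h)w-C(1,qh)w\|,\qquad h\in\Q^\times,
$$
is null.
\end{lemma}

\begin{proof}
Suppose that $D(h)\ge\varepsilon>0$ for infinitely many $h$, and let $k\in\N$. Among these $h$ we can pick $h_1,\dots,h_k$ so that the sets $\{h_i,qh_i\}$ are pairwise disjoint. Let $v_i$ be the unit vector in the direction of $C(1,h_i)w-C(1,qh_i)w$, and put
$$
\psi_i(t):=U_{t+h_i}v_i-U_{t+qh_i}v_i.
$$
Then $\|\psi_i(t)\|\le2$ and
$$
D(h_i)=\E_t\langle U_{t/(t+1)}w,\psi_i(t)\rangle.
$$
For $i\ne j$, expanding $\E_t\langle\psi_i(t),\psi_j(t)\rangle$ gives four averages, two with each sign. They are all equal by \eqref{E:two}, so $\E_t\langle\psi_i(t),\psi_j(t)\rangle=0$. By the Cauchy--Schwarz inequality,
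$$
k\varepsilon\le\E_t\Big\langle U_{t/(t+1)}w,\sum_{i=1}^k\psi_i(t)\Big\rangle
\le\|w\|\,\Big(\E_t\Big\|\sum_{i=1}^k\psi_i(t)\Big\|^2\Big)^{1/2}\le2\sqrt k\,\|w\|.
$$
This is false for large $k$.
\end{proof}

On the other hand, dilating both arguments multiplies $C$ by $U_q^{-1}$. Comparing the two facts gives decay away from the invariant vectors.

\begin{lemma}\label{L:Three}
If $\Pi u=0$, then the function $h\mapsto\|C(1,h)u\|$ is null.
\end{lemma}

\begin{proof}
Since $\|C(1,h)\|\le1$, the vectors $u$ for which the conclusion holds form a closed subspace. The vectors $w-U_q^{-1}w$, with $w\in\CH$ and $q\in\Q^\times$, span a dense subspace of $\ker\Pi$, because a vector is orthogonal to all of them exactly when it is invariant. So we can assume that $u=w-U_q^{-1}w$. Writing $h':=1/(qh)$ and using \eqref{E:sym}, we get
\begin{align*}
C(1,h)u&=C(1,h)w-C(q,qh)w\\
&=\big(C(1,h)-C(1,qh)\big)w+\big(C(qh,1)-C(qh,q)\big)w\\
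&=\big(C(1,h)-C(1,qh)\big)w+U_{qh}^{-1}\big(C(1,h')-C(1,qh')\big)w.
\end{align*}
Hence $\|C(1,h)u\|\le D(h)+D(h')$. As $h\mapsto h'$ is a bijection of $\Q^\times$, the result follows from Lemma~\ref{L:Dilate}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Correlation}}
Fix $s\in G\setminus\{0,\infty\}$. Brahmagupta's identity
$$
(st+d)^2-d(s+t)^2=(s^2-d)(t^2-d)
$$
shows that, for all but finitely many $t$,
\begin{equation}\label{E:cocycle}
r(s\oplus t)=\frac{(s^2-d)(t^2-d)}{(s+t)(st+d)}=r(s)\,r(t)\,\frac{t}{(t+s)(t+d/s)}.
\end{equation}
The factor $r(t)$ cancels in the inner product, and by \eqref{E:sym} we obtain
$$
\big|\E_t\langle U_{r(s\oplus t)}u,U_{r(t)}u\rangle\big|
=\big|\langle U_{r(s)}C(s,d/s)u,u\rangle\big|
\le\|C(1,d/s^2)u\|\,\|u\|.
$$
The map $s\mapsto d/s^2$ is at most two-to-one, so the right side is a null function of $s$ by Lemma~\ref{L:Three}.\qed

\section{Invariant means - Construction and convolution}\label{S:Means}

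\subsection{Construction}
We use the classical fact that every commutative semigroup carries a mean that is unchanged by its translations \cite{Da57}. The following consequence is standard; compare \cite[Proposition~2.4]{BM17}.

\begin{lemma}\label{L:Existence}
There is an invariant mean on $\Q$.
\end{lemma}

\begin{proof}
Take translation invariant means $\mu_+$ on $(\Q,+)$ and $\mu_\times$ on $(\Q^\times,\cdot)$, and let $\mu(F):=\E_{x\sim\mu_\times}\E_{y\sim\mu_+}F(xy)$. In the average $\E_{x\sim\mu_\times}\E_{y\sim\mu_+}F(qxy+h)$, the inner substitution $y\mapsto y-h/(qx)$ removes $h$, and then the outer substitution $x\mapsto x/q$ removes $q$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Convolution}}
Let $F$ be a bounded function on $\Q\cup\{\infty\}$. For fixed $s\in\Q$ with $s^2\ne d$, the affine substitution $t\mapsto(d-s^2)t-s$ turns $s\oplus t$ into $s+1/t$, by \eqref{E:law}. Since $\nu$ is invariant,
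$$
(\mu*\nu)(F)=\E_{s\sim\mu}\E_{t\sim\nu}\,F\Big(s+\frac1t\Big).
$$
In particular, $\mu*\nu$ gives no mass to $\infty$ and is a mean on $\Q$. For $q\in\Q^\times$ and $h\in\Q$, we substitute $t\mapsto qt$ in the inner average and then use the invariance of $\mu$, to get
$$
\E_{s\sim\mu}\E_{t\sim\nu}\,F\Big(q\Big(s+\frac1t\Big)+h\Big)
=\E_{s\sim\mu}\E_{t\sim\nu}\,F\Big(qs+h+\frac1t\Big)
=\E_{s\sim\mu}\E_{t\sim\nu}\,F\Big(s+\frac1t\Big).
$$
Thus $\mu*\nu$ is invariant.\qed

\section{Proof of the regularity results}\label{S:Proof}

Theorem~\ref{T:Ergodic} is now proved. We pass to sets of integers by Furstenberg's correspondence principle \cite{Fu77}, applied to dilations as in \cite{FH17}. We include the short construction.

\subsection{The representation attached to a set}\label{SS:Correspondence}
Let $\delta:=\bar d_\Phi(\Lambda)$, and choose a non-principal ultrafilter $\omega$ on $\N$ along which $|\Lambda\cap\Phi_K|/|\Phi_K|$ tends to $\delta$. The formula
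$$
M(F):=\lim_{K\to\omega}\frac1{|\Phi_K|}\sum_{k\in\Phi_K}F(k)
$$
defines a mean on $\Q_{>0}$. By the F\o lner property it is unchanged under dilation by positive integers, and hence under dilation by positive rationals.

Equip the bounded functions on $\Q_{>0}$ with the form $\langle F,F'\rangle:=M(F\overline{F'})$. Factoring out the vectors of norm zero and completing, we get a Hilbert space $\CH$, on which $(U_qF)(x):=F(|q|x)$ defines a unitary representation of $\Q^\times$. Let $f:=\mathbf 1_\Lambda$. The numbers $\langle U_qf,f\rangle$ are real, and for $A,B\in\N$ we have
\begin{equation}\label{E:corr}
\langle U_{A/B}f,f\rangle=\langle U_Af,U_Bf\rangle\le\bar d_\Phi(A^{-1}\Lambda\cap B^{-1}\Lambda).
\end{equation}
Also $\|f\|\le1$, and since the constant function $1$ is an invariant unit vector,
\begin{equation}\label{E:proj}
\|\Pi f\|\ge\langle f,1\rangle=\delta.
\end{equation}

\subsection{Proof of Theorem~\ref{T:Parametric}}\label{SS:End}
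Let $d:=-\beta/\alpha$ and $\lambda:=\alpha/\gamma$, so that
$$
\frac{P_1(m,n)}{P_2(m,n)}=\lambda\,r(m/n).
$$
Apply Theorem~\ref{T:Ergodic} with $u:=f$, $v:=U_\lambda^{-1}f$, and $N>\varepsilon^{-2}$. By \eqref{E:proj} we have $\langle\Pi u,v\rangle=\|\Pi f\|^2\ge\delta^2$, so for some $j\le N$,
$$
\E_{t\sim\mu_j}\langle U_{\lambda r(t)}f,f\rangle>\delta^2-\varepsilon.
$$
Since $\mu_j$ gives mass zero to bounded sets, the set of $t\in\Q$ with $\langle U_{\lambda r(t)}f,f\rangle>\delta^2-\varepsilon$ is unbounded. It is symmetric about $0$, because $r$ is odd and $U_{-1}$ is the identity. Hence it contains arbitrarily large numbers $t=m/n$ with $m,n\in\N$. For large $t$ we have $\lambda r(t)>1$, that is, $P_1(m,n)>P_2(m,n)>0$. Now \eqref{E:corr} with $A=P_1(m,n)$ and $B=P_2(m,n)$ gives the asserted bound. This proves Theorem~\ref{T:Parametric}, and with it Theorems~\ref{T:Density} and \ref{T:Partition}.\qed

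\subsection{Two extensions}
Neither of the following remarks is used above.

\begin{remarks}
$\bullet$ Theorem~\ref{T:Parametric} remains true if a term $\beta'mn$ with $\beta'\in\Z$ is added to $P_1$, a generality also covered in \cite{FKM24}. In this case $r(t)=P(t)/t$, where $P(t):=t^2+pt-d$ and $p:=\beta'/\alpha$, and we form $G$ from the ring $\Q[X]/(X^2-pX-d)$. The identities \eqref{E:law} and \eqref{E:cocycle} become
$$
s\oplus t=s-\frac{P(s)}{s+t+p},\qquad r(s\oplus t)=r(s)\,r(t)\,\frac{t}{(t+s+p)(t+d/s)},
$$
and Theorem~\ref{T:Ergodic} follows as before, with $d/(s(s+p))$ in place of $d/s^2$. Since $r$ is no longer odd, we apply that theorem both to $U_q$ and to $\sgn(q)U_q$, which has no nonzero invariant vector, and add the two results. Outside a bounded set we have $1+\sgn r(t)=2\cdot\mathbf 1_{t>0}$. So the argument of Section~\ref{SS:End} applies with $N>4\varepsilon^{-2}$ and with the mean $F\mapsto\mu_j(2\cdot\mathbf 1_{t>0}\,F)$ in place of $\mu_j$.

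$\bullet$ The proof of Theorem~\ref{T:Ergodic} uses only that $\Q$ is an infinite field. Let $R$ be an infinite integral domain of characteristic different from $2$, with field of fractions $L$, and let $a,b,c\in R\setminus\{0\}$ with $ac$ a square in $R$. Let $M$ be a dilation invariant mean on $R\setminus\{0\}$, and suppose that $f=\mathbf 1_\Lambda$ satisfies $M(f)>0$. Such an $M$ exists if $\Lambda$ has positive upper density along a multiplicative F\o lner sequence, and also for some class $\Lambda$ of any finite coloring. Regard $M$ as a mean on $L^\times$ and construct $\CH$ as in Section~\ref{SS:Correspondence}, with $(U_qF)(x):=F(qx)$. With $d:=-b/a$, Theorem~\ref{T:Ergodic} over $L$ gives $\langle U_{r(t)/2}f,f\rangle>0$ for infinitely many $t=m/n$, where $m,n\in R$. Only finitely many $t$ lead to $x=y$ or $xyz=0$ in \eqref{E:param}. Hence \eqref{E:abc} has a solution with distinct $x,y\in\Lambda$ and $z\in R\setminus\{0\}$. In particular, \cite[Theorems~1.2 and 1.4]{DFKS26} remain true for real quadratic fields, and also when only one of their two square conditions is assumed. Both questions are raised in the introduction of that paper.
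\end{remarks}

\end{document}
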